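\documentclass[11pt]{article}

\usepackage{amsmath, amssymb, amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}{Remark}
\newtheorem{remarks}[remark]{Remarks}
\def\states{\varOmega}
\def\statesG{\widehat\varOmega}
\def\PG{\widehat P}
\def\piG{\hat\pi}
\def\reals{\mathbb{R}}
\def\ints{\mathbb{Z}}
\def\torus{\mathbb{T}}
\def\eps{\varepsilon}
\def\TV{\mathrm{TV}}
\def\calE{\mathcal{E}}
\def\calG{\mathcal{G}}
\def\Hel{\mathcal{H}}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\KL}{KL}
\DeclareMathOperator{\rd}{rd}

\begin{document}

\title{\bf On the mixing time of the Metropolis algorithm for hard discs}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}\noindent
The Metropolis algorithm was invented to sample configurations of hard discs
by displacing one disc at a time over a short distance. We prove that it mixes
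rapidly at positive density. For $N$ discs of unit diameter on a
$d$-dimensional torus of side~$L$, with step-size~$h$, the mixing time from
the worst start is of order $N(L/h)^2$, to within a factor $\log^2L$. This
holds at all densities below $2^{-(d+1)}$ when $h>2$, and at densities up to a
constant times~$h^d$ for every smaller fixed~$h$. The proof passes through a
finite approximation to the chain, for which a logarithmic Sobolev inequality
is available.
\end{abstract}

\section{Discussion}
The first Markov chain Monte Carlo experiment, that of Metropolis et
al.~\cite{MRRTT}, concerned hard discs. There are $N$ non-overlapping discs of
unit diameter in a square of side~$L$ with periodic boundary conditions. In
one step we select a disc, propose to displace it by a vector chosen uniformly
at random (u.a.r.) from $[-h,h]^2$, and accept the proposal unless it creates
an overlap. The uniform distribution on configurations is stationary. How long
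does the chain take to get there?

In the regime of physical interest, $L$ grows while the step-size~$h$ and the
density stay fixed. To our knowledge, no polynomial bound has been proved in
this regime, however small the density. We supply one: $O(N^2\log^2N)$ steps
suffice from every start, and order~$N^2$ steps are necessary. If $h>2$, the
density may be anything below~$1/8$. For smaller~$h$ it may be as large as a
constant times~$h^2$. The corresponding statements hold in every dimension.

There are two difficulties. Low density is a constraint only on average, and
the discs may start in tightly packed lumps or walls where hardly any can
move. Also, the state space is continuous. The usual tool for sharp bounds on
such chains is a logarithmic Sobolev inequality, and here there is none, as
one sees by testing against the indicator of a tiny set.

We take our cue from Jerrum~\cite{Jer}, who asked when a finite chain is a
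faithful substitute for a continuous one. His idea is to couple the two for
the duration of one mixing time, keeping separate accounts of the error in
position and the probability of failure. Provided the dynamics does not
magnify errors in position, it is enough that the accuracy of a single step be
inverse polynomial in the mixing time. He uses this to pass from an ideal
chain, known to mix rapidly, to its implementation. We travel in the other
direction, in three stages.

\begin{enumerate}
\item The Metropolis chain does not magnify errors in position. It therefore
inherits the mixing time of its counterpart on a grid whose mesh~$\delta$ is
only polynomially small.

\item On the grid, the chain with \emph{global} moves, in which a disc may
jump anywhere, satisfies a logarithmic Sobolev inequality. The constant
deteriorates like $\log(L/\delta)$, which by stage~1 is $O(\log L)$.

\item Global moves can be simulated by local ones at the diffusive cost
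$(L/h)^2$, even through tightly packed regions.
\end{enumerate}

The question of the rate of convergence is given prominence in the survey of
Diaconis~\cite{Dia}. Diaconis, Lebeau and Michel~\cite{DLM} obtain the
spectral gap for fixed~$N$ as $h\to0$, under a condition that in our units
reads $N=O(L)$, so that the density vanishes as $L$ grows. Sparse jammed
packings~\cite{Bor,Kah} show that such a condition is needed if arbitrarily
small steps are allowed. Kannan, Mahoney and Montenegro~\cite{KMM} prove rapid
mixing for local moves in one dimension (see also Randall and
Winkler~\cite{RW}), and discuss the obstacles to going further. For global
moves they obtain mixing time $O(N\log N)$ at densities below $2^{-(d+1)}$, a
threshold that Hayes and Moore~\cite{HM} raise to $0.154$ in the plane. Later
work~\cite{HPP,KVZ,GJMPPS} reaches higher densities with dynamics that create
and destroy discs. None of this covers local displacements at positive density
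in dimension $d\geq2$.

Several devices below are borrowed. The final coalescence in stage~1 is as
in~\cite{RW,HM}. Stage~2 follows the outline of Marton's proof for spin
systems~\cite{Mar}, and compares expectations through a Poisson equation, as
in~\cite{BN,RR}. What we have to add is an estimate that survives hard
constraints and a fine mesh. In stage~3, the outward and return sweep is
standard for the exclusion process~\cite{Qua,DSC}. Making exchanges between
places with the same surroundings is an idea from moving particle lemmas for
lattice gases~\cite{SY}, and travelling groups of vacancies appear in the
study of kinetically constrained models~\cite{BT}.

We should be clear about scope. The discs are indistinguishable, the boundary
conditions are periodic, and the disc to be moved is chosen at random
(in~\cite{MRRTT} the discs were taken in turn). The densities we reach are
well short of the value, near $0.7$ in the plane, at which simulations place
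the end of the fluid phase.

\section{Definitions and preliminaries}
Fix $d\geq2$ and let $\torus:=(\reals/L\ints)^d$, with Euclidean distance
$|\cdot|$ and maximum distance $|\cdot|_\infty$. We speak of ``discs'' in
every dimension. The state space~$\states$ consists of the $N$-element subsets
of~$\torus$ whose points are at pairwise distance at least~1. The
\emph{density} is $\varphi:=2^{-d}v_dN/L^d$, where $v_d$ is the volume of the
unit ball. We write $x+b$ and $x-a$ for the addition and removal of a point.
For $0<h\leq L/2$, the Metropolis kernel~$P$ acts on $x\in\states$ as follows.
\begin{enumerate}
\item Choose $a\in x$ u.a.r., and a target $b\in a+[-h,h]^d$ u.a.r.
\item If $x-a+b\in\states$, move there; otherwise stay at~$x$.
\end{enumerate}
This kernel is reversible with respect to the uniform distribution~$\pi$. As
in~\cite{Jer}, we measure mixing by
$$
\tau_1:=\min\big\{t:\|P^t(x,\cdot)-P^t(x',\cdot)\|_\TV\leq e^{-1}
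\text{ for all }x,x'\in\states\big\}.
$$
After $k\tau_1$ steps the distance from~$\pi$ is at most $e^{-k}$.

The constants implied by $O(\cdot)$ and~$\lesssim$ depend only on~$d$ and on
the parameters $h_0,\varphi_0$ of Theorem~\ref{thm:main}, and $L$ is assumed
large in terms of these. Note that $N=O(L^d)$.

Next, the finite chain. Choose $\delta\in[\frac12L^{-d-3},L^{-d-3}]$ so that
$L/\delta$ is an odd integer. The \emph{sites} are the points of
$V:=(\delta\ints/L\ints)^d$. There are $D:=\delta^{-d}$ of them per unit
volume, and $M:=L^dD$ in all. A set of sites, of any size, is \emph{legal} if
its points are at pairwise distance at least $\sigma:=1-\delta\sqrt d$. Let
$\statesG$ be the family of legal $N$-sets, and $\piG$ the uniform
distribution on it. Rounding to the nearest site, denoted by $\rd$, maps
$\states$ into~$\statesG$. The kernel~$\PG$ on~$\statesG$ is defined like~$P$,
with the displacement chosen u.a.r.\ from the $m_h=O(h^dD)$ points of
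$\delta\ints^d\cap[-h,h]^d$.

For $g:\statesG\to\reals$ and sites $a,b$, put
$$
W(a,b):=\sum_\eta\big(g(\eta+a)-g(\eta+b)\big)^2,\qquad
S_\ell:=\sum_{|a-b|_\infty\leq\ell}W(a,b),\qquad S:=S_{L/2},
$$
where $\eta$ runs over the $(N-1)$-sets with $\eta+a,\eta+b\in\statesG$. Thus
$S$ accounts for all global moves, while the Dirichlet form of~$\PG$ is
\begin{equation}\label{eq:dirichlet}
\calE(g):=\langle g,(I-\PG)g\rangle_{\piG}=\frac{S_h}{2Nm_h|\statesG|}.
\end{equation}

Write $\KL$ for relative entropy, and
$\Ent_\mu f:=\mu(f\log f)-\mu(f)\log\mu(f)$. We need one result from the
literature, due to Miclo~\cite{Mic}.

\begin{theorem}\label{thm:miclo}
Let $Q$ be a Markov kernel on a finite set, reversible with respect to a
positive distribution~$\mu$. If
$\alpha\Ent_\mu(g^2)\leq\langle g,(I-Q^2)g\rangle_\mu$ for all~$g$, then
$\KL(\nu Q\,\|\,\mu)\leq(1-\alpha)\KL(\nu\,\|\,\mu)$ for all
distributions~$\nu$.
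\end{theorem}

\section{Main result}
\begin{theorem}\label{thm:main}
For each $d\geq2$ there is a $c_0>0$ with the following property. Suppose that
$h_0,\varphi_0>0$ satisfy
\begin{itemize}
\item $\varphi_0<2^{-(d+1)}$, if $h_0>2$;
\item $\varphi_0\leq c_0h_0^d$, if $h_0\leq2$.
\end{itemize}
Then there are $c_1,c_2,L_0>0$ such that
$$
c_1N(L/h)^2\;\leq\;\tau_1\;\leq\;c_2N(L/h)^2\log^2L
$$
whenever $L\geq L_0$, $h_0\leq h\leq L/2$ and $0<\varphi\leq\varphi_0$.
\end{theorem}

\begin{remarks}
\begin{itemize}
\item At fixed density and step-size, the mixing time is $N^{1+2/d}$ to within
a factor $O(\log^2N)$.

\item For $h_0>2$, the range of densities is the one obtained in~\cite{KMM}
for global moves, which are the case $h=L/2$.

\item The permitted density has to depend on the step-size; see
\S\ref{sec:lower}.

\item We take $c_0<2^{-(2d+1)}$, so that $\varphi_0<2^{-(d+1)}$ in both cases.
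\end{itemize}
\end{remarks}

The three stages of the argument are the next three lemmas. All of them assume
the hypotheses of the theorem.

\begin{lemma}\label{lem:approx}
There is a constant $c>0$ such that, if $t\leq c/\delta$ and
$\|\PG^t(y,\cdot)-\piG\|_\TV\leq1/20$ for all $y\in\statesG$, then
$\tau_1\leq2t$.
\end{lemma}

\begin{lemma}\label{lem:global}
For all $g:\statesG\to\reals$, we have
$\Ent_{\piG}(g^2)\lesssim(\log L)\,S/(M|\statesG|)$.
\end{lemma}

\begin{lemma}\label{lem:local}
For all $g:\statesG\to\reals$, we have $S\lesssim(L/h)^{d+2}S_h$.
\end{lemma}

Lemmas \ref{lem:global} and~\ref{lem:local} are proved in \S\ref{sec:global}
and~\S\ref{sec:local}, and the lower bound on~$\tau_1$ in~\S\ref{sec:lower}.

\begin{proof}[Proof of the upper bound in Theorem~\ref{thm:main}]
By Lemmas \ref{lem:global} and~\ref{lem:local}, together
with~(\ref{eq:dirichlet}),
$$
\Ent_{\piG}(g^2)\lesssim N(L/h)^2(\log L)\,\calE(g).
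$$

The eigenvalues of~$\PG$ are at least $-1/2$. To see this, consider the
proposal kernel of a lone disc on~$V$. Its eigenvalues are products of numbers
$\sin(my)/(m\sin y)$, with $m$ odd and $0\leq y\leq\pi/2$. Such a number is
negative only if $y>\pi/m$, and then $m\sin y\geq2$. So all these numbers, and
their products, lie in $[-1/2,1]$. Holding the other discs fixed at~$\eta$
replaces this kernel by a principal submatrix plus a non-negative diagonal
matrix, which preserves the lower bound on the quadratic form. Summing
over~$\eta$ gives the claim.

It follows that $\langle g,(I-\PG^2)g\rangle_{\piG}\geq\calE(g)/2$, so
Theorem~\ref{thm:miclo} applies with $1/\alpha\lesssim N(L/h)^2\log L$. The
initial relative entropy is at most $N\log M$. By Pinsker's inequality, the
grid chain is within $1/20$ of~$\piG$ after $t\lesssim N(L/h)^2\log^2L$ steps.
Since $\delta t\lesssim L^{-1}\log^2L$, Lemma~\ref{lem:approx} completes the
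proof.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:approx}]
First couple a step of~$P$ from~$x$ with a step of~$\PG$ from $\rd(x)$. Select
corresponding discs $a$ and~$\rd(a)$. The grid target is the rounding of a
uniform point in a cube whose centre and side are within $O(\delta)$ of those
of $a+[-h,h]^d$. Hence, except with probability $O(\delta/h)$, we can make it
equal to $\rd(b)$, where $b$ is the continuous target. The decisions to accept
then agree, unless the distance from~$b$ to some point of~$x$ is within
$2\delta\sqrt d$ of~1. The proposal cube meets $O((h+1)^d)$ of these shells,
each of volume $O(\delta)$. So, except with probability $O(\delta)$, the new
grid state is the rounding of the new continuous state.

Thus the error in position stays at $O(\delta)$, and only the probability of
failure accumulates. For the continuous chain $(X_s)$, from any start,
\begin{equation}\label{eq:rounded}
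\|\mathrm{law}(\rd(X_t))-\piG\|_\TV\leq1/20+O(\delta t).
\end{equation}

Now take two copies $(X_s)$, $(X'_s)$ of the continuous chain.
By~(\ref{eq:rounded}) we may couple them so that $\rd(X_t)=\rd(X'_t)$, except
with probability $1/10+O(\delta t)$. Pair the discs that have the same
rounding, and run for $t$ further steps, always selecting paired discs. By the
same estimate as above, each step can be coupled so that, except with
probability $O(\delta)$, both copies propose the very same target and take the
same decision. A pair of discs that has moved then coincides exactly.

If no step fails, we have $X_{2t}=X'_{2t}$ unless some disc of~$X_t$ has never
moved. In that event $\rd(X_{2t})$ meets $\rd(X_t)$. By translation
invariance, a sample from~$\piG$ meets a given set of $N$ sites with
probability at most $N^2/M=o(1)$. So, conditioning on~$X_t$ and
using~(\ref{eq:rounded}) again, the event has probability at most
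$1/20+O(\delta t)+o(1)$. Altogether,
$\Pr[X_{2t}\neq X'_{2t}]\leq3/20+O(\delta t)+o(1)$, which is less than
$e^{-1}$ if $c$ is small.
\end{proof}

\section{Global moves}\label{sec:global}
In this section we prove Lemma~\ref{lem:global}. Let $B(a)$ be the set of
sites at distance less than~$\sigma$ from~$a$, and $\Delta$ its size. Put
$$
\theta:=\frac{N\Delta}M,\qquad\kappa:=\frac{\Delta}{(1-\theta)M},\qquad
\beta:=N\kappa=\frac\theta{1-\theta}.
$$
Since $\theta=(1+O(\delta))2^d\varphi$, we have $\theta<1/2$, and $1-\beta$ is
bounded below by a positive constant.

It is convenient here to label the discs. Let $\mu$ be uniform on the legal
$N$-tuples. For any $x\in V^N$, legal or not, let
$F_j(x):=V\setminus\bigcup_{l\neq j}B(x_l)$, a set of at least $(1-\theta)M$
sites. Write $x^{j\to z}$ for $x$ with its $j$th coordinate changed to~$z$.
Let $E_j$ and $\Var_j$ denote mean and variance when $x_j$ is resampled
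uniformly from $F_j(x)$. On legal tuples, these are the conditional mean and
variance under~$\mu$. Set
$$
\calG:=\sum_j\mu(\Var_jg).
$$
As $|F_j|\geq M/2$, we have $\calG\leq S/(M|\statesG|)$. It is therefore
enough to show that $\Ent_\mu(g^2)\lesssim\calG\log M$. We may assume that
$g>0$ and $\mu(g^2)=1$. Let $\nu:=g^2\mu$.

\subsection{One disc at a time}
Fix $i$ and a legal prefix $(x_1,\ldots,x_{i-1})$, and let
$J:=\{i,\ldots,N\}$. Let $\mu'$ and $\nu'=f^2\mu'$ be the conditional laws
given the prefix, where $f>0$ is a multiple of~$g$. Put
$\calG':=\sum_{j\in J}\mu'(\Var_jf)$. When the prefix is drawn from~$\nu$, the
mean of $\mu'(\Var_jf)$ is $\mu(\Var_jg)$, so the mean of~$\calG'$ is at
most~$\calG$.

Let $p$ and~$q$ be the laws of~$x_i$ under $\nu'$ and~$\mu'$. If $U_x$ denotes
the uniform law on $F_i(x)$, then $q=\mu'(U_x)$. We compare both with the
intermediate law $q':=\nu'(U_x)$. The key estimate, proved in the next
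subsection, is
\begin{equation}\label{eq:key}
\sum_{z\in V}\big(q'(z)-q(z)\big)^2\lesssim\frac\Delta{M^2}\,\calG'.
\end{equation}

All three laws are supported outside $\bigcup_{j<i}B(x_j)$. Under~$\mu'$, a
given site~$z$ there lies in $B(x_j)$ with probability at most~$\kappa$ for
each $j>i$. Hence $q(z)\geq(1-\beta)/M$. Write
$\Hel(p,q):=\sum_z(\sqrt{p(z)}-\sqrt{q(z)})^2$. Since
$y\log y-y+1\lesssim(\log M)(\sqrt y-1)^2$ for $0\leq y\leq M/(1-\beta)$,
$$
\KL(p\,\|\,q)\lesssim(\log M)\,\Hel(p,q)
\leq2(\log M)\big(\Hel(p,q')+\Hel(q',q)\big).
$$
Now $p$ is the $\nu'$-average of the laws $(f^2/E_if^2)\,U_x$. By joint
convexity of~$\Hel$,
$$
\Hel(p,q')\leq\nu'\bigg(2-\frac{2E_if}{\sqrt{E_if^2}}\bigg)
\leq2\nu'\bigg(\frac{\Var_if}{E_if^2}\bigg)=2\mu'(\Var_if).
$$
Also $\Hel(q',q)\leq\sum_z(q'(z)-q(z))^2/q(z)\lesssim(\Delta/M)\,\calG'$,
by~(\ref{eq:key}). Average over the prefix and sum over~$i$. The chain rule
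for relative entropy gives
$$
\Ent_\mu(g^2)=\KL(\nu\,\|\,\mu)\lesssim(\log M)(1+N\Delta/M)\,\calG
\lesssim\calG\log M,
$$
as required.

\subsection{The key estimate}
For $w:V\to\reals$, let $\bar w$ be its mean over~$V$, let $Aw(a)$ be its mean
over $B(a)$, and let $\|w\|^2:=\sum_zw(z)^2$. The operator~$A$ preserves means
and does not increase norms. Fix $u:V\to\reals$ with $\|u\|=1$, and define
$\Phi(x):=\sum_zu(z)U_x(z)$ on~$V^J$. By duality, (\ref{eq:key}) will follow
from
\begin{equation}\label{eq:dual}
\big(\nu'(\Phi)-\mu'(\Phi)\big)^2\lesssim\Delta M^{-2}\,\calG'.
\end{equation}

We first record the effect of one disc on another. Let $F\subseteq V$, and let
$U^a$ and~$U^b$ be uniform on $F\setminus B(a)$ and $F\setminus B(b)$, both
sets having at least $(1-\theta)M$ elements. Then, for $w\geq0$,
\begin{equation}\label{eq:influence}
\|U^a-U^b\|_\TV\leq\kappa,\qquad
\sum_zw(z)\,|U^a(z)-U^b(z)|\leq\kappa\big(Aw(a)+Aw(b)+4\bar w\big).
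\end{equation}
The first bound holds because the larger set has at most $\Delta$ sites
outside the smaller. For the second, compare each law with the uniform law
on~$F$. In the case of~$U^a$, the difference is at most $\kappa/\Delta$ on
$B(a)$ and at most $2\kappa/M$ elsewhere.

Given $w\geq0$ and $s\geq0$, say that $\psi:V^J\to\reals$ has \emph{type}
$(w,s)$ if
$$
|\psi(x^{j\to a})-\psi(x^{j\to b})|\leq w(a)+w(b)+s
\qquad\text{for all $x$, $a$, $b$ and $j\in J$.}
$$
By~(\ref{eq:influence}), $\Phi$ has type $(w_0,4\bar w_0)$, where
$w_0:=\kappa A|u|$ and $\bar w_0\leq\kappa/\sqrt M$.

Let $k:=|J|$ and $E:=k^{-1}\sum_{l\in J}E_l$. Suppose $\psi$ has type $(w,s)$,
and consider the effect on $E_l\psi$ of changing $x_j$ from $a$ to~$b$. If
$l=j$ there is none. If $l\neq j$, couple the two new values $z,z'$ of~$x_l$
optimally. The effect is at most $w(a)+w(b)+s$ plus the expectation of
$\mathbf 1_{z\neq z'}(w(z)+w(z')+s)$, which is controlled
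by~(\ref{eq:influence}). Therefore $E\psi$ has type
$$
(1-1/k)\,\big(w+\kappa Aw,\ (1+\kappa)s+4\kappa\bar w\big).
$$
Put $\gamma:=(1-1/k)(1+\kappa)\leq1-(1-\beta)/k$. By induction, $E^t\Phi$ has
a type $(Av_t,s_t)$ with $v_t\geq0$ and
$$
\|v_t\|\leq\gamma^t\kappa,\qquad\bar v_t=\gamma^t\bar w_0,\qquad
s_t\leq4\gamma^t(1+\kappa t)\,\bar w_0.
$$
The oscillation of $E^t\Phi$ thus decays geometrically, while its mean
under~$\mu'$ is constant. So the series
$\psi:=k^{-1}\sum_{t\geq0}(E^t\Phi-\mu'(\Phi))$ converges, and
$$
\sum_{l\in J}(I-E_l)\psi=\Phi-\mu'(\Phi).
$$
Summing the types, and using $\kappa k\leq1$, we find that $\psi$ has a type
$(Av,s)$ with $\|v\|\lesssim\kappa$ and $s\lesssim\kappa/\sqrt M$.

At this point the hard constraint helps. If $x$ is legal, each site lies in at
most $3^d$ of the sets $B(x_l)$, so
$\sum_l(Av(x_l))^2\leq3^d\|v\|^2/\Delta$. Consequently
$$
\Gamma(x):=\sum_{l\in J}\frac1{|F_l(x)|}\sum_{z\in F_l(x)}
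\big(\psi(x^{l\to z})-\psi(x)\big)^2
\lesssim\frac{\|v\|^2}\Delta+\frac{N\|v\|^2}M+Ns^2\lesssim\frac\Delta{M^2}.
$$
Finally, draw $x$ from~$\mu'$ and obtain $x^l$ from it by resampling the $l$th
coordinate. The pair $(x,x^l)$ is exchangeable, so
$$
\nu'(\Phi)-\mu'(\Phi)=\frac12\sum_{l\in J}
\mathbb E\Big[\big(f(x)^2-f(x^l)^2\big)\big(\psi(x)-\psi(x^l)\big)\Big].
$$
Factor the difference of squares and apply Cauchy--Schwarz. The square of the
right-hand side is at most $2\calG'\,\mu'(f^2\Gamma)$. This
proves~(\ref{eq:dual}), and with it Lemma~\ref{lem:global}.

\section{Local moves}\label{sec:local}
We prove Lemma~\ref{lem:local} by the method of paths. A \emph{move}
$(\zeta;u,u')$ takes $\zeta+u\in\statesG$ to $\zeta+u'\in\statesG$. Suppose
that each pair $(x,x')$ in some family is joined by a random path of at most
$\ell$ moves. The \emph{load} on a move is the expected number of times it is
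used, summed over the family. If all loads are $O(1)$, Cauchy--Schwarz gives
\begin{equation}\label{eq:paths}
\sum_{(x,x')}\big(g(x)-g(x')\big)^2\lesssim
\ell\sum_{(\zeta;u,u')}\big(g(\zeta+u)-g(\zeta+u')\big)^2,
\end{equation}
where the second sum is over the moves that can occur.

We begin with a reduction to long jumps. Suppose that to each legal
$(N-1)$-set~$\eta$ we have assigned a set $G(\eta)$ of at least $M/2$
sites~$c$ with $\eta+c\in\statesG$. Call $(\eta,c,a)$ a \emph{task} if
$c\in G(\eta)$, $\eta+a\in\statesG$ and $|a-c|_\infty\geq L/8$. Let $S^*$ be
the sum of $(g(\eta+c)-g(\eta+a))^2$ over all tasks. At most $M/8$ sites~$c$
have $|a-c|_\infty<L/8$. So for every term $(\eta,a,b)$ of~$S$, at least $M/4$
sites~$c$ make both $(\eta,c,a)$ and $(\eta,c,b)$ tasks. Averaging over these,
$$
S\leq16S^*.
$$

Tasks will be carried out along straight lines. Fix a constant $\rho>0$ and an
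integer $n\geq2$ with
\begin{equation}\label{eq:spacing}
L/(10n)-\delta\geq20\rho.
\end{equation}
A \emph{row} is given by a site~$z$ and a vector $v\in\delta\ints^d$ with
$L/10\leq|v|_\infty<L/2$. It has \emph{stations} $0,1,\ldots,n$, centred at
the sites $z_k:=z+\rd(kv/n)$. By~(\ref{eq:spacing}), the centres are at least
$20\rho$ apart. The \emph{core}~$C_k$ and the \emph{hull}~$H_k$ of station~$k$
consist of the sites within distance $\rho$ and~$8\rho$, respectively,
of~$z_k$. The station is \emph{open} if $\eta$ has no point in
$H_k\setminus C_k$, and \emph{closed} otherwise. The merit of this definition
is that rearranging the contents of cores does not change which stations are
open.

Let $S^*(z,v)$ be the part of~$S^*$ contributed by tasks with $c\in C_0$ and
$a\in C_n$. Each task is counted in $|C_0|^2$ rows, so
\begin{equation}\label{eq:rows}
S\lesssim D^{-2}\sum_{z,v}S^*(z,v).
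\end{equation}

\subsection{``Long step'' case}\label{sec:long}
Suppose $h\geq80$. Take $\rho:=1/4$ and $n:=\lceil L/h\rceil$, which
satisfy~(\ref{eq:spacing}), and let $G(\eta)$ consist of all~$c$ with
$\eta+c\in\statesG$. A core can now hold at most one point of a legal set.

Fix a row, and a task $(\eta,c,a)$ in it. Call station~$k$ \emph{active} if it
is open or if $k\in\{0,n\}$. Mark a site~$p_k$ in each station as follows. Put
$p_0:=c$ and $p_n:=a$, and for $0<k<n$:
\begin{itemize}
\item if $k$ is closed, let $p_k$ be the first point of~$\eta$ in
$H_k\setminus C_k$, in some fixed order;
\item if $k$ is open, let $p_k$ be the point of~$\eta$ in~$C_k$, or, if there
is none, a site of~$C_k$ chosen independently and u.a.r.
\end{itemize}
The set $\eta\cup\{p_0,\ldots,p_n\}$ is legal, and the path will run through
subsets of it.

List the active stations as $0=k_0<\cdots<k_m=n$. Starting from $\eta+c$,
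exchange the status, occupied or vacant, of the marked sites at stations
$k_{i-1}$ and~$k_i$. Do this for $i=1,\ldots,m$, and then for
$i=m-1,\ldots,1$. The net effect is to exchange the status of $p_0$ and~$p_n$,
so we arrive at $\eta+a$. An exchange between stations $k<l$ requires no action
if the two sites have the same status. Otherwise, since the marked sites
between them are all occupied, we pass the vacancy from one end to the other
by $l-k$ moves between consecutive marked sites. The whole path has at most
$2n$ moves.

To bound the load, fix a move $(\zeta;u,u')$ with
$\{u,u'\}=\{p_{j-1},p_j\}$. Specify, in one of $O(1)$ ways, whether stations
$j-1$ and~$j$ are active and whether the sweep is outward or returning. For
every other station, $\zeta$ agrees with~$\eta$ on $H_k\setminus C_k$. So we
know the active stations and the exchange in progress. The direction of the
move gives the status of the two sites being exchanged, and $\zeta$ gives that
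of the other active marked sites. Undoing the earlier exchanges, we learn
which cores were empty at the outset.

Suppose, then, that $t$ of the marked sites were chosen at random. At all
times $t+1$ marked sites are vacant, so $\zeta$ lacks exactly $t$ marked sites
besides $u$ and~$u'$. These lie in the active cores missed by $\zeta+u+u'$, and
can be placed in at most $|C_0|^t$ ways. Each placement determines the task
and the random choices, and the latter have probability $|C_0|^{-t}$. The load
is therefore $O(1)$, and (\ref{eq:paths}) yields
$$
S^*(z,v)\lesssim n\sum_{j=1}^n\ \sum_{u\in H_{j-1},\,u'\in H_j}W(u,u').
$$
Here $|u-u'|_\infty\leq L/(2n)+\delta+4\leq h$.

Now sum over rows. Given $j$, $u$ and~$u'$, there are $O(D^2)$ choices for
$(z_{j-1},z_j)$. Each fixes $v/n$ to within~$\delta$ in every coordinate,
leaving $O(n^d)$ choices for $(z,v)$. By~(\ref{eq:rows}),
$S\lesssim n^{d+2}S_h$, which is Lemma~\ref{lem:local} in this case.

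\subsection{``Medium step'' case}
Suppose $2<h_0\leq h<80$. By \S\ref{sec:long}, it suffices to show that
$S_{80}\lesssim S_{h_0}$. Let $\eps:=(h_0-2)/4$. We claim that
$$
S_\ell\lesssim S_{\ell/2+1+\eps}\qquad(\ell\leq80).
$$
The iterates of $\ell\mapsto\ell/2+1+\eps$ converge to $2+2\eps<h_0$, so a
bounded number of applications of the claim will do.

Consider a term $(\eta,a,b)$ of~$S_\ell$. If $|a-b|<\sigma$, it already occurs
on the right. Otherwise $\eta+a+b$ is legal. If $\eta$ has a point~$p$ within
$1+\eps$ of the midpoint of $a$ and~$b$, move $p$ to~$b$ and then $a$ to~$p$.
Given either move, whichever of $a,b$ is not involved in it is one of the
$O(1)$ nearby points of~$\zeta$, so the load is $O(1)$. If there is no
such~$p$, move $a$ to a site chosen u.a.r.\ within~$\eps$ of the midpoint, and
from there to~$b$. Given either move, the other endpoint has $O(D)$ possible
positions, while the intermediate site has probability $O(1/D)$. Again the
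load is $O(1)$, and the claim follows from~(\ref{eq:paths}).

\subsection{``Short step'' case}
There remains the case $h_0\leq2$ and $h<80$. Put $\lambda:=h_0/2\leq1$. We
show that $S\lesssim L^{d+2}S_\lambda$.

A single vacancy can no longer travel through a packed region, so we use a
large empty ball instead. Set
$$
K:=\lceil20/\lambda\rceil^d,\qquad\rho:=50\sqrt d/\lambda,\qquad
n:=\lfloor L/(250\rho)\rfloor.
$$
Comparing volumes, we see that a ball containing $K$ points of a legal set has
radius at least $8/\lambda$. Condition~(\ref{eq:spacing}) holds, and
consecutive centres in a row are at most $130\sqrt d\,\rho$ apart. Let
$G(\eta)$ consist of the sites at distance more than $300\sqrt d\,\rho$
from~$\eta$. This excludes at most $N(601\sqrt d\,\rho)^dD$ sites. As
$\varphi\leq c_0(2\lambda)^d$, the number excluded is at most $M/2$ for a
suitable $c_0=c_0(d)$. For any task in a row, $\eta$ then misses the hulls
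$H_0$, $H_1$ and~$H_2$.

We build the paths in four layers.

\paragraph{Crossings.}
Suppose $\zeta+y,\zeta+y'\in\statesG$, where $y$ and~$y'$ are at the same
distance~$R$ from a point $s\in\torus$. Suppose also that
$8/\lambda\leq R=O(1)$, and that no point of~$\zeta$ is nearer than~$R$
to~$s$. Let $w$ be the unit vector from~$y$ towards~$s$. For $x\in\zeta$, the
inequality $|x-s|\geq R$ says that $2R\langle x-y,w\rangle\leq|x-y|^2$. So for
$\lambda/4\leq t\leq R$,
$$
|x-(y+tw)|^2\geq(1-t/R)\,|x-y|^2+t^2\geq\sigma^2+t^2-t/R
\geq\sigma^2+\lambda^2/32.
$$
Hence every site within $\lambda^2/100$ of $y+tw$ is at distance at
least~$\sigma$ from~$\zeta$. The same is true along the radius to~$y'$.

Divide the two radii into intervals with lengths in $[\lambda/4,\lambda/2]$.
Within $\lambda^2/100$ of each division point other than $y$ and~$y'$, choose
a site, called a \emph{waypoint}, independently and u.a.r. Taking the disc
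through the waypoints leads from $\zeta+y$ to $\zeta+y'$ in $O(1)$ moves, each
of length at most~$\lambda$. We call this a \emph{crossing}.

\paragraph{Cavities.}
Let $k\in\{K-1,K\}$, and let $\omega$ be a legal set of $N+k$ sites. A
\emph{cavity} of~$\omega$ at $s\in\torus$ is a set~$T$ of $k$ points
of~$\omega$ nearest to~$s$, ties being broken in any way. It represents the
state $\omega\setminus T$. Assume that $\omega$ has $K$ points within distance
$O(1)$ of~$s$. Two cavities at~$s$ differ only on a sphere about~$s$. If they
do differ, the closed ball bounded by this sphere contains at least
$k+1\geq K$ points, so its radius is at least $8/\lambda$. The two states are
therefore joined by at most~$k$ crossings.

Now let $s$ run along a segment on which the assumption holds throughout. On a
piece of unit length, only $O(1)$ points of~$\omega$ matter. Any two of them
are equidistant from~$s$ either everywhere on the segment or at no more than
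one point. Between these isolated ties the cavity can be kept constant, and by
continuity it is still a cavity at the ends. So we can \emph{drag} the cavity
along the segment, using $O(1)$ moves on each unit piece, all within distance
$O(1)$ of that piece. We fix a rule for doing so in which only the waypoints
are random.

\paragraph{Transfers.}
Suppose $\xi+p,\xi+q\in\statesG$, where $p$ and~$q$ lie in different cores of
a row. Let $o$ be a station whose hull misses $\xi+p+q$. Its core has room for
$K$ fixed balls of radius $1/4$ whose centres are at least~2 apart. Choose a
site, called a \emph{token}, independently and u.a.r.\ from each ball. Let
$\omega$ be $\xi$ together with the tokens. A \emph{transfer} from $p$ to~$q$,
based at~$o$, has three phases.
\begin{enumerate}
\item The tokens form the cavity of $\omega+p$ at~$z_o$, and it represents
$\xi+p$. Drag it to~$p$.
\item The cavity now contains~$p$. Deleting~$p$ gives a cavity of~$\omega$
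at~$p$ that represents the same state. Drag it to~$q$.
\item Adding~$q$ gives a cavity of $\omega+q$ at~$q$ that represents the same
state. Drag it to~$z_o$, where it consists of the tokens and represents
$\xi+q$.
\end{enumerate}
The three segments are taken along the row. We check below that the assumption
needed for dragging holds in the transfers we use.

\paragraph{The path.}
Fix a row, and a task $(\eta,c,a)$ in it. List the open stations below~$n$ as
$k_0<\cdots<k_m$, and put $k_{m+1}:=n$. The list begins $0,1,2$. We start from
$\eta+c$, and call the point~$c$ the \emph{cargo}. When round~$i$ begins, the
core at~$k_i$ holds only the cargo, and the cores at $k_{i+1}$ and~$k_{i+2}$
are empty. All transfers in round~$i$ are based at~$k_{i+2}$. Sites in
different cores \emph{correspond} if they have the same position relative to
the centres.
\begin{itemize}
\item In round $i=0,\ldots,m-3$, transfer the cargo to the corresponding site
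at~$k_{i+1}$. Then transfer the points in the core at~$k_{i+3}$, in a fixed
order, to the corresponding sites at~$k_i$.
\item In round $m-2$, transfer the cargo to~$a$.
\item Finally, undo all transfers other than those of the cargo, in reverse
order and with the same bases. Each is counted with the round that it undoes.
\end{itemize}
Since the stations $k_0,\ldots,k_m$ are open, all the states between transfers
are legal. The last of them is $\eta+a$.

Round~$i$ involves $O(1)$ transfers, and takes place along the stretch of
stations from $k_i$ to~$k_{i+3}$. All but four of these stations are closed,
and so contain a point of~$\omega$. If the stretch has at least $K+4$
stations, every point~$s$ on our segments is within distance $O(1)$ of $K$
closed stations. If it has fewer, $s$ is within distance $O(1)$ of the $K$
tokens. This justifies the dragging. Each station belongs to at most four
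stretches. Hence the path has $O(n)$ moves, of which only $O(1)$ occur within
a bounded distance of any given site.

\paragraph{The load.}
Fix a move $(\zeta;u,u')$. We count the tasks, together with the tokens of the
current transfer, that can give rise to it. Let $\omega^*$ be the set in which
the cavity is being dragged, namely $\omega+p$, $\omega$ or $\omega+q$,
according to the phase. It consists of~$\zeta$ and some further points within
distance $O(1)$ of~$u$. There are $K+1$ of these in phases 1 and~3, and $K$ in
phase~2. Each has $O(D)$ possible positions.

The set~$\omega^*$ agrees with~$\eta$ on $H_k\setminus C_k$ for every~$k$, so
it determines the open stations. There are then $O(1)$ possibilities for the
round, and for the cores that contain $p$ and~$q$. The tokens are the points
of~$\omega^*$ in the core of the base. If one of $p,q$ belongs to~$\omega^*$,
it is one of $O(1)$ points in its core. We distinguish two kinds of transfer.
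\begin{itemize}
\item In round $m-2$, the site~$c$ corresponds to~$p$, and $a=q$. It remains
to choose those of $p,q$ that are not in~$\omega^*$.
\item In any other round, $p$ and~$q$ determine each other, so a site has to
be chosen for them only in phase~2. On the outward journey, $c$ corresponds to
the cargo, and $a$ has to be chosen. On the return, $a$ is one of the $O(1)$
points of~$\omega^*$ in~$C_n$, and $c$ has to be chosen.
\end{itemize}
For either kind we choose one further site in phases 1 and~3, and two in
phase~2, each in $O(D)$ ways. After that, $\eta$ is recovered by returning the
contents of the cores to their original places. There are thus $O(D^{K+2})$
possibilities in all.

The tokens have probability $O(D^{-K})$. Each of $u,u'$ saves another factor
of order~$D$. For either it is a waypoint, which takes a given value with
probability $O(1/D)$, or it is an endpoint of the crossing, and then it is a
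point of $\omega^*\setminus\zeta$ that did not need to be chosen. So the load
is $O(1)$.

By~(\ref{eq:paths}), $S^*(z,v)\lesssim n\sum W(u,u')$, where the sum is over
pairs with $|u-u'|_\infty\leq\lambda$ and $u$ within distance $O(1)$ of a
station. A given~$u$ is that close to a station in $O(nDM)$ rows. Now
(\ref{eq:rows}) gives
$$
S\lesssim n^2(M/D)\,S_\lambda\lesssim L^{d+2}S_\lambda,
$$
and the proof of Lemma~\ref{lem:local} is complete.

\section{A lower bound and a counterexample}\label{sec:lower}
We first prove the lower bound in Theorem~\ref{thm:main}. For this we return
to the continuous chain, and label the discs in a uniformly random order. Let
$\chi(a):=\cos(2\pi a_1/L)$, where $a_1$ is the first coordinate of~$a$, and
let $f(x):=\sum_i\chi(x_i)$. By translation invariance, $f$ has mean zero. One
step changes~$f$ by $O(h/L)$, so
$\langle f,(I-P)f\rangle_\pi\lesssim(h/L)^2$.

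We claim that $\pi(f^2)\gtrsim N$. Let $Y_i:=\chi(x_i)-E_i\chi(x_i)$, where
$E_i$ is the conditional expectation given the other discs. Conditionally,
$x_i$ is uniform on a set that fills at least half of~$\torus$. Hence
$\pi(fY_i)=\pi(Y_i^2)\gtrsim1$. As in~(\ref{eq:influence}), moving~$x_i$
changes the conditional law of another disc~$x_j$ by at most $1/N$ in total
variation, and so changes $Y_j$ by at most $2/N$. Since $E_iY_i=0$, it follows
that $|\pi(Y_iY_j)|\leq4/N$ for $i\neq j$. Thus $Y:=\sum_iY_i$ satisfies
$\pi(Y^2)\leq8N$, and the claim follows from
$N^2\lesssim\pi(fY)^2\leq\pi(f^2)\,\pi(Y^2)$.

So $r:=\langle f,Pf\rangle_\pi/\pi(f^2)$ satisfies
$1-r\lesssim h^2/(NL^2)$. If $r>0$, the spectral theorem and Jensen's
inequality give, for every~$k$,
$$
r^{k\tau_1}\|f\|_2\leq\|P^{k\tau_1}f\|_2\leq2e^{-k}\|f\|_\infty.
$$
Letting $k\to\infty$, we obtain $1-\tau_1(1-r)\leq r^{\tau_1}\leq e^{-1}$,
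that is, $\tau_1\geq(1-e^{-1})/(1-r)$. The last inequality is trivial if
$r\leq0$. In both cases $\tau_1\gtrsim N(L/h)^2$, which completes the proof of
Theorem~\ref{thm:main}.

Finally, no single density can serve for all step-sizes in the plane.
B\"or\"oczky's construction~\cite{Bor}, adapted to the torus by H\"ollmer et
al.~\cite{HNLMK}, gives packings of arbitrarily small density in which each
disc is blocked in all directions by those it touches. From such a packing,
almost every proposal is rejected once $h$ is below some positive value.
Repeating the packing periodically preserves both that value and the density,
and gives arbitrarily large tori with $\tau_1=\infty$. So $\varphi_0$ must
tend to zero with~$h_0$.

\begin{remark}
We do not know whether the rate $h_0^d$ is best possible, nor what power of
$\log L$ belongs in the mixing time. For $h_0>2$, the paths of
\S\ref{sec:local} are valid at any density. The main obstacle to passing
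$2^{-(d+1)}$ is therefore Lemma~\ref{lem:global}, which concerns global moves
only.
\end{remark}

\end{document}
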